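\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\BA}{\mathbb A}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BF}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\form}[1]{\langle #1\rangle}
\newcommand{\et}{\mathrm{et}}
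\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\BGL}{BGL}

\begin{document}

\begin{center}
{\LARGE Monic inversion for unimodular elements\\[4pt] of projective modules}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let $A$ be a commutative ring, let $P$ be a finitely generated projective $A[T]$-module and let $f\in A[T]$ be monic. Quillen and Suslin proved that $P$ is free whenever $P_f$ is free. The corresponding question for a single free summand goes back to Roitman \cite{Ro}.

\begin{question}\label{q}
Suppose that $P_f$ has a unimodular element. Does $P$ have one?
\end{question}

Let $A$ be Noetherian of dimension $d$ and let $P$ have rank $r$. Roitman studied the case of a local ring. For $r>d$, a unimodular element always exists, by Plumstead \cite{Pl}. Bhatwadekar \cite{Bh} treated rank two. When $A$ contains an infinite field, Bhatwadekar and Sridharan \cite{BS} gave an affirmative answer for $r=d$. Keshari and Tikader \cite{KT} extended this to $2r\geq d+3$, provided that $P$ is extended from $A$ or the singular locus of $A$ is small; for extended modules over affine $\ol\BF_p$-algebras they reach $2r\geq d+2$. To our knowledge, the question was open below this range even for smooth complex algebras.

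Our first result (\ref{main1}) has no hypothesis on rank, dimension or singularities.

\begin{theorem}\label{1a}
Let $A$ be a ring containing an infinite field and let $P$ be a projective $A[T]$-module. If $P_f$ has a unimodular element for some monic $f$, then $P/TP$ has a unimodular element.
\end{theorem}

Over such rings, this answers (\ref{q}) for extended modules, and hence for all modules if $A$ is regular (\ref{reg}).

Our second result (\ref{main2}) settles Roitman's question for all rings containing $\BQ$.

\begin{theorem}\label{1b}
Let $A$ be a $\BQ$-algebra and let $P$ be a projective $A[T]$-module. If $P_f$ has a unimodular element for some monic $f$, then $P$ has a unimodular element.
\end{theorem}

We do not settle (\ref{q}) for non-extended modules in positive characteristic, nor for rings containing no infinite field.

The plan of proof has a parallel in Keshari's work on blowup rings \cite{Ke}, which builds on Suslin, Murthy and Bhatwadekar. There the problem is first localised along a closed set, by inverting $1+gR$. It is then reduced to a curve, where divisibility of $SK_1$ supplies the power needed to apply Suslin's theorem on completing rows. We localise along $\Spec A[T]$ inside an affine space, using the henselisation, and obtain a curve over a regular base. The obstructions beyond the top Chern class are torsion after adjoining $\sqrt{-1}$, and divisibility in a relative Picard group of this curve kills them.

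The obstruction theory is that of Morel \cite{Mo} and Asok--Fasel \cite{AF}; torsion is also played against divisibility in \cite{Fa}. The proof of (\ref{rigid}) adapts Suslin's rigidity argument \cite{Su,SV}, a quadratic version of which appears in \cite{AD}. The proof of (\ref{vanish}) combines the effacement argument of Quillen and Gabber \cite{CHK} with the dilations in Quillen's patching theorem \cite{Qu}.

\section{Preliminaries}

Rings are commutative and projective modules are finitely generated. An element $p\in P$ is {\it unimodular} if $\varphi(p)=1$ for some $\varphi\in P^*$.

We use the affine Horrocks theorem of Quillen and Suslin in the following form (see \cite{Qu} and \cite{La}, Chapter V).

\begin{theorem}\label{horrocks}
Let $P$ be a projective $A[T]$-module and $N$ a projective $A$-module. If $P_f\simeq N[T]_f$ for a monic $f$, then $P\simeq N[T]$.
\end{theorem}

An extension $R\subset R[b]$ with $b^2,b^3\in R$ is called {\it elementary subintegral}. The next theorem is due to Traverso and Swan \cite{Sw}.

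\begin{theorem}\label{semi}
Let $A$ be a reduced affine algebra over a field. Its seminormalisation $A^+$ is obtained by finitely many elementary subintegral extensions, and $\Pic A^+[T]=\Pic A^+$.
\end{theorem}

The following lemma is known (compare \cite{Bh}). We include a proof.

\begin{lemma}\label{sub}
Let $R\subset R'=R[b]$ be elementary subintegral and let $P$ be a projective $R$-module of rank $\geq2$. If $P'=P\otimes R'$ has a unimodular element, then so does $P$.
\end{lemma}

\begin{proof}
Write $P'=R'p'\oplus Q$ with $p'$ unimodular. For $x\in Q$ and $\psi\in Q^*$, consider the automorphisms $E_x(a,q)=(a,q+ax)$ and $E^\psi(a,q)=(a+\psi(q),q)$. Since $P'=P+bP$, some $p\in P$ is congruent to $p'$ modulo $bP'$. Thus $p=(1+bc,bq_1)$ with $c\in R'$ and $q_1\in Q$.

As $Q$ has positive rank, there are $x_j\in Q$ and $\psi_j\in bQ^*$ such that the elements $y_j=\psi_j(x_j)$ have sum $bc$. The automorphism $E_{(y_j-1)x_j}E^{\psi_j}E_{x_j}$ sends $(1,0)$ to $(1+y_j,y_j^2x_j)$. Applying all of these and then $E_{bq_1}$ to $p'$, we get a unimodular element $p''\equiv p$ modulo $b^2P'$. Since $b^2R'\subset R$, we have $p''\in P$. It is unimodular over $R$, because $R'$ is integral over $R$.
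\end{proof}

We collect some facts on henselian pairs. For (1) and (2), see \cite{St}, More on Algebra. Part (3) follows from Zariski's main theorem by lifting an idempotent. Part (4) is due to Gabber \cite{Ga}.

\begin{proposition}\label{hensel}
Let $(B,I)$ be a henselian pair.
\begin{enumerate}
\item[(1)] Reduction modulo $I$ is bijective on isomorphism classes of projective modules.
\item[(2)] Finite $B$-algebras, and $B[[T]]$, are henselian along the ideal generated by $I$. Henselisation of pairs commutes with quotients.
\item[(3)] If $E$ is a $B$-algebra of finite type with $E/IE$ finite over $B/I$, then $E=E_1\times E_2$ with $E_1$ finite over $B$ and $IE_2=E_2$.
\item[(4)] If $X$ is proper over $B$, then the \'etale cohomology of a torsion sheaf on $X$ equals that of its restriction to $X\otimes_BB/I$.
\end{enumerate}
\end{proposition}

Next is Gabber's presentation theorem (\cite{CHK}, Theorem 3.1.1). It matters for us that (1) holds on the whole of $Y$.

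\begin{theorem}\label{gabber}
Let $S$ be a smooth connected affine variety of dimension $d$ over an infinite field. Let $Y\subsetneq S$ be closed and let $x\in S$. There exist a morphism $\phi=(\psi,\tau):S\to\BA^{d-1}\times\BA^1$ and open sets $V\subset\BA^{d-1}$ and $x\in U\subset\psi^{-1}(V)$ such that
\begin{enumerate}
\item[(1)] $\psi|_Y:Y\to\BA^{d-1}$ is finite;
\item[(2)] $Y\cap U=Y\cap\psi^{-1}(V)$;
\item[(3)] $\phi|_U$ is \'etale, restricts to a closed immersion $Y\cap U\to V\times\BA^1$, and satisfies $U\cap\phi^{-1}\phi(Y\cap U)=Y\cap U$.
\end{enumerate}
\end{theorem}

From now on, $k$ is $\BQ$, $\BF_p(u)$, or an infinite algebraic extension of $\BF_p$. Every infinite field contains such a field. We use $\BA^1$-homotopy theory over the prime field $k_0$. A scheme is {\it essentially smooth} if it is Noetherian and is a filtered limit of smooth $k_0$-varieties with affine \'etale transition maps. Functors are extended to these schemes by direct limits. Spaces are $\BA^1$-localised, $\pi_n$ denotes a homotopy sheaf, and cohomology is Nisnevich cohomology unless marked otherwise.

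The following theorem is due to Morel \cite{Mo}; for (1) in this generality, see Asok, Hoyois and Wendt \cite{AHW}.

\begin{theorem}\label{morel}
\begin{enumerate}
\item[(1)] For $X$ affine and essentially smooth, $[X,\BGL_r]$ is the set of isomorphism classes of vector bundles of rank $r$ on $X$.
\item[(2)] The determinant gives $\pi_1\BGL_r=\Gm$. The fibre of $\BGL_{r-1}\to\BGL_r$ is $\BA^r\setminus0$. For $r\geq3$, it is $(r-2)$-connected and $\pi_{r-1}=K_r^{MW}$.
\item[(3)] For $n\geq2$, the sheaf $\pi_n$ of a pointed space is strictly $\BA^1$-invariant, that is, its cohomology is $\BA^1$-invariant.
\end{enumerate}
\end{theorem}

Thus a bundle on such an $X$ has a unimodular element if and only if its classifying map lifts to $\BGL_{r-1}$.

Let $M$ be a strictly $\BA^1$-invariant sheaf with an action of $\Gm$, and let $L$ be a line bundle on $S$. We write $M^L$ for the twist of $M$ by the $\Gm$-torsor of $L$. It is a sheaf on smooth $S$-schemes, isomorphic to $M$ wherever $L$ is trivial. Its cohomology with supports is $\BA^1$-invariant and satisfies \'etale excision.

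\begin{lemma}\label{obs}
Let $\CE\to\CB$ be a map of spaces with simply connected fibre $\CF$, where $\CB$ is connected and $\pi_1\CB=\Gm$. Let $X$ be essentially smooth, let $\xi:X\to\CB$ be a map, and let $L$ be the associated line bundle. Let $(Y_j)$ be a cofiltered system of essentially smooth schemes mapping to $X$. Suppose that $\xi$ lifts to $\CE$ over some $Y_j$ and that
\[
\varinjlim_j H^{n+1}(X,Y_j;\pi_n(\CF)^L)=0\qquad(n\geq2).
\]
Then $\xi$ lifts to $\CE$.
\end{lemma}

\begin{proof}
Use the Moore--Postnikov tower $(\CE_n)$, with $\CE_1=\CB$ (\cite{Mo}, Appendix B; \cite{AF}, Section 6). Suppose that we have a lift to $\CE_{n-1}$ over $X$, together with a homotopy to the given lift over $Y_j$. The obstruction to lifting both to $\CE_n$ lies in $H^{n+1}(X,Y_j;\pi_n(\CF)^L)$. It is natural in $Y_j$, so it vanishes after changing $j$. This is needed only finitely often: for $n\geq\dim X$ we forget $Y_j$, since the absolute groups $H^{n+1}(X,-)$ vanish.
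\end{proof}

The following theorem is due to Asok, Fasel and Hopkins (\cite{AFH}, Section 5).

\begin{theorem}\label{afh}
Let $r\geq3$ and let $\theta:\BA^r\setminus0\to K(\BZ(r),2r-1)$ represent the generator of motivic cohomology in that bidegree. Over a field which is not formally real, $\theta$ induces isomorphisms on all $\pi_n\otimes\BQ$.
\end{theorem}

Both spaces in (\ref{afh}) are $(r-2)$-connected, and $\pi_{r-1}(\theta)$ is the surjection $K_r^{MW}\to K_r^M$. Hence the fibre of $\theta$ is simply connected.

Finally we recall the Rost--Schmid complex (\cite{Mo}, Chapters 3--5; see also \cite{BY}). The contractions $M_{-j}$ of $M$ satisfy $M_{-j}(F)\subset M(F(t_1,\ldots,t_j))$. In the Grothendieck--Witt ring $\GW(F)$, put $\epsilon=-\form{-1}$ and $h=1-\epsilon$. In $K_1^{MW}(F)$ we have
\begin{equation}\label{mw}
[xy]=[x]+\form{x}[y],\qquad[x^{-1}]=\epsilon[x],\qquad[x^{2m}]=mh[x].
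\end{equation}
In (2) and (3) below, the usual twists by determinant lines are left implicit.

\begin{theorem}\label{rs}
Let $M$ be strictly $\BA^1$-invariant and let $X$ be essentially smooth. In {\rm (2)} and {\rm (3)}, assume that $k_0=\BQ$.
\begin{enumerate}
\item[(1)] There is a complex with terms
\[
C^j(X,M)=\bigoplus_{x\in X^{(j)}}M_{-j}\bigl(\kappa(x),\det(\mathfrak m_x/\mathfrak m_x^2)^*\bigr)
\]
whose chains supported in a closed set $Z$ compute $H_Z^*(X,M)$.
\item[(2)] For $j\geq2$, $M_{-j}(F)$ is a $\GW(F)$-module. There are $\GW(F)$-bilinear products $K_1^{MW}(F)\times M_{-j-1}(F)\to M_{-j}(F)$, residues $\partial_v:M_{-j}(F)\to M_{-j-1}(\kappa(v))$, and transfers for finite extensions. Transfers are transitive and satisfy the projection formulas and $\partial_v\tr=\sum_{v'|v}\tr\partial_{v'}$. On the function field of a smooth proper curve over a field, $\sum_v\tr\partial_v=0$.
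\item[(3)] The component of the differential from $z$ to $w$ is $\sum_v\tr_{\kappa(v)/\kappa(w)}\partial_v$, where $v$ runs over the points above $w$ of the normalisation of $\ol{\{z\}}$. This formula defines $\partial$ for coefficients in $M_{-j}$, $j\geq2$, at points of any codimension. It commutes with smooth pullback. If $u$ is a unit at $w$, then
\[
\partial_w(\form{u}a)=\form{u(w)}\partial_wa,\qquad
\partial_w([u]a)=\epsilon[u(w)]\partial_wa.
\]
If $a$ is unramified at $v$ and $\varpi$ is a uniformiser, then $\partial_v([\varpi]a)$ is the specialisation of $a$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{twist}
These statements also hold for $M^L$ on $S$-schemes. Indeed, an action of $\Gm$ gives a morphism $M\to\underline{\rm Hom}(\Gm,M)=M\oplus M_{-1}$. So a unit $u$ acts by $a\mapsto a+[u]\delta(a)$, for a morphism of sheaves $\delta:M\to M_{-1}$. On the term at $x$, it therefore acts through $u(x)$, which gives an automorphism of the restriction of $M$ to smooth $\kappa(x)$-schemes. Products, and transfers between extensions of $\kappa(x)$, are functorial in this restricted sheaf. Hence they do not depend on a local trivialisation of $L$ on $S$.
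\end{remark}

\section{Main Theorem 1}

In this section we prove (\ref{1a}). The first lemma will let us move the zeros of a section from $V(f)$ to $V(T)$.

\begin{lemma}\label{vanish}
Let $S=\Spec B$ be a smooth affine $k$-variety, or an essentially smooth limit of such varieties. Let $M^L$ be a twisted sheaf as above, with $L$ a line bundle on $S$. Let $\Phi$ be the family of closed subsets of $\BA^1_S=\Spec B[t]$ which do not meet $V(t)$. Then
\[
G^i:=\varinjlim_{Z\in\Phi}H^i_Z(\BA^1_S,M^L)=0\qquad(i\geq2).
\]
\end{lemma}

\begin{proof}
By passing to limits, we may assume that $S$ is a smooth connected affine $k$-variety of dimension $d$. Put $T=t^{-1}$. Every member of $\Phi$ lies in the zero set of an element of $1+tB[t]$. So the sets $V(g)\cap\{T\neq0\}$, with $g\in B[T]$ monic, are cofinal in $\Phi$. Fix $\gamma\in G^i$.

\medskip
{\it Step 1. For each closed point $x\in S$, there is $s\in B$ with $s(x)\neq0$ such that $\gamma$ has a representative supported in $V(s)$.}

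By (\ref{rs})(1), $\gamma$ has a representative supported in a set $Z\in\Phi$ of codimension $\geq2$, which we may assume nonempty. Its closure $\ol Z$ in $\Spec B[T]$ is finite over $S$ and has dimension $<d$. Hence its image $Y$ is a proper closed subset of $S$.

Apply (\ref{gabber}) to $Y$ and $x$. The bundle $L$ is trivial on an open neighbourhood $U'$ of the finite set $\{x\}\cup(Y\cap\psi^{-1}\psi(x))$. Replace $V$ by $V\setminus\psi(Y\setminus U')$, and then $U$ by $U\cap U'\cap\psi^{-1}(V)$. Now $L|_U$ is trivial.

The set $F=(\psi\times1)(\ol Z)$ is closed in $\BA^{d-1}\times\Spec k[T]$ and finite over $\BA^{d-1}$. Therefore
\[
Z'=(\psi\times1)^{-1}(F)\cap\{T\neq0\}
\]
belongs to $\Phi$, and it contains $Z$. We claim that $\gamma$ becomes zero in $H^i_{Z'}(U\times\Gm,M)$.

Put $W=V\times\Gm$ and $F_W=F\cap W$. By (\ref{gabber}), the map $\phi\times1:U\times\Gm\to\BA^1_W$ is an \'etale neighbourhood of the image $Z_1$ of $Z\cap(U\times\Gm)$. Moreover, $Z_1$ is finite over $W$ and lies above $F_W$. By excision, the restriction of $\gamma$ comes from
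\[
H^i_{Z_1}(\BA^1_W,M)=H^i_{Z_1}(\BP^1_W,M).
\]
Enlarge the support of this class to $\BP^1\times F_W$. The resulting class vanishes on the section $\infty$. By homotopy invariance on $\BP^1\setminus0$, it vanishes on the section $1$. By homotopy invariance again, it vanishes in $H^i_{\BA^1\times F_W}(\BA^1_W,M)$. Pulling back by $\phi\times1$ proves the claim.

Choose $s$ with $x\in D(s)\subset U$. By the localisation sequence, $\gamma$ has a representative supported in $Z'\cap V(s)$.

\medskip
{\it Step 2. Dilation.}
For $\lambda\in B$, let $\rho_\lambda$ be the $S$-endomorphism $t\mapsto\lambda t$ of $\BA^1_S$. Inverse image under $\rho_\lambda$ preserves $\Phi$, so $\rho_\lambda^*$ acts on $G^i$. We have $\rho_1^*=1$ and $\rho_0^*=0$.

Suppose that $\gamma$ is represented with support $Z_s\subset V(s)$, and let $\mu\in B$. Under the homotopy $(t,u)\mapsto(\lambda+u\mu s)t$, the inverse image of $Z_s$ is the set $\rho_\lambda^{-1}(Z_s)\times\BA^1$. Homotopy invariance with supports gives
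\[
\rho_{\lambda+\mu s}^*\gamma=\rho_\lambda^*\gamma\qquad\text{for all }\lambda,\mu\in B.
\]
By Step 1, such elements $s$ generate the unit ideal. Write $1=\sum\mu_js_j$ and add the terms one at a time. We get $\gamma=\rho_1^*\gamma=\rho_0^*\gamma=0$.
\end{proof}

\begin{lemma}\label{reduce}
It suffices to prove {\rm (\ref{1a})} and {\rm (\ref{1b})} when $A$ is a seminormal affine $k$-algebra with connected spectrum and $P$ has rank $r\geq3$. For {\rm (\ref{1b})} we may take $k=\BQ$.
\end{lemma}

\begin{proof}
After replacing $f$ by a power, we have $p\in P$ and $\varphi\in P^*$ with $\varphi(p)=f$. These data are defined over an affine $k$-subalgebra of $A$, and both conclusions are stable under base change. Unimodular elements lift modulo nilpotents. So we may assume that $A$ is affine and reduced, with connected spectrum. If $r=1$, then $P$ is free by (\ref{horrocks}). If $r\geq2$, then (\ref{semi}) and (\ref{sub}) let us assume that $A$ is seminormal. Then $\det P\simeq L_0[T]$ for an invertible $A$-module $L_0$. If $r=2$, we have $P_f\simeq(A\oplus L_0)[T]_f$, and (\ref{horrocks}) applies again.
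\end{proof}

\begin{notation}\label{model}
Let $A$ and $P$ be as in (\ref{reduce}). Write $A$ as a quotient of a polynomial ring over $k$, and let $(B,I)$ be the henselisation of that ring along the kernel. Let $D$ be the henselisation of $B[T]$ along $IB[T]$. Thus $B/I=A$ and $D/ID=A[T]$. Put
\[
S=\Spec B,\qquad C=\Spec D,\qquad\pi:C\to S.
\]
Both schemes are connected and essentially smooth. For $c\in k$, the substitution $T\mapsto c$ extends to $D$ and defines a section $\sigma_c$ of $\pi$.

By (\ref{hensel})(1), $P$ lifts to a projective $D$-module $\wt P$. Put $\wt P_0=\sigma_0^*\wt P$ and $L=\det\wt P_0$. By (\ref{semi}) and (\ref{hensel})(1), we have $\det\wt P\simeq\pi^*L$.
\end{notation}

\begin{lemma}\label{monic}
In the situation of {\rm (\ref{model})}, the following hold.
\begin{enumerate}
\item[(1)] For every monic $g\in B[T]$, we have $D/gD=B[T]/(g)$. Hence $H^*_{V(g)}(C,M^L)=H^*_{V(g)}(\BA^1_S,M^L)$, and likewise after inverting $T$.
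\item[(2)] If $P_f$ has a unimodular element for a monic $f$, then $\wt P_g$ has a unimodular element for some monic $g\in B[T]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ring $B[T]/(g)$ is finite over $B$, so it is its own henselisation by (\ref{hensel})(2). Thus $C$ is a limit of \'etale neighbourhoods of $V(g)$, and excision applies.

(2) We may assume that $\varphi(p)=f$. Lift $p$ and $\varphi$ to $\wt p\in\wt P$ and $\wt\varphi\in\wt P^*$, and put $F=\wt\varphi(\wt p)$. Then $F$ comes from an \'etale $B[T]$-algebra $D_1$ with $D_1/ID_1=A[T]$. The ring $D_1/(F,I)=A[T]/(f)$ is finite over $A$. By (\ref{hensel})(2) and (3), the henselisation $D/FD$ of $D_1/FD_1$ is finite over $B$. So $FD$ contains a monic $g\in B[T]$, and $\wt p$ is unimodular in $\wt P_g$.
\end{proof}

\begin{proposition}\label{move}
In the situation of {\rm (\ref{model})}, suppose that $P_f$ has a unimodular element for a monic $f$. Then $\wt P_T$ and $\wt P_0$ have unimodular elements.
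\end{proposition}

\begin{proof}
Put $X=\Spec D_T$ and $Y_g=\Spec D_{Tg}$, where $g$ runs over the monic polynomials in $B[T]$. By (\ref{monic})(2), the classifying map of $\wt P_T$ lifts to $\BGL_{r-1}$ over some $Y_g$. By (\ref{monic})(1) and (\ref{vanish}), with $t=T^{-1}$,
\[
\varinjlim_gH^{n+1}\bigl(X,Y_g;\pi_n(\BA^r\setminus0)^L\bigr)=0\qquad(n\geq2).
\]
So $\wt P_T$ has a unimodular element, by (\ref{obs}) and (\ref{morel}).

By (\ref{hensel})(2), the map $B[T]\to B[[T]]$ extends to $D$. As $B[[T]]$ is $T$-adically complete, $\wt P\otimes_DB[[T]]\simeq\wt P_0[[T]]$. Hence there are $p\in\wt P_0[[T]]$ and $\varphi\in\wt P_0^*[[T]]$ with $\varphi(p)=T^e$ for some $e$. Truncating both modulo $T^{e+1}$, we obtain polynomial elements with
\[
\varphi(p)\in T^e(1+TB[T]).
\]
Thus $\wt P_0[T,T^{-1}]$ has a unimodular element after inverting some element of $1+TB[T]$.

Apply (\ref{obs}) to $X=\Spec B[T,T^{-1}]$ and its localisations at elements of $1+TB[T]$. The required limits vanish by (\ref{vanish}), this time with $t=T$. So $\wt P_0[T,T^{-1}]$ has a unimodular element. Setting $T=1$ gives one in $\wt P_0$.
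\end{proof}

\begin{theorem}\label{main1}
Let $A$ be a ring containing an infinite field and let $P$ be a projective $A[T]$-module. If $P_f$ has a unimodular element for some monic $f$, then $P/TP$ has a unimodular element.
\end{theorem}

\begin{proof}
By (\ref{reduce}), we may work in the situation of (\ref{model}). Then $P/TP=\wt P_0/I\wt P_0$, and (\ref{move}) applies.
\end{proof}

\begin{corollary}\label{reg}
Let $A$ contain an infinite field. Question {\rm \ref{q}} has an affirmative answer if $P$ is extended from $A$. In particular, it has an affirmative answer if $A$ is regular.
\end{corollary}

\begin{proof}
An extended module is isomorphic to $(P/TP)[T]$. Over a regular ring containing a field, every projective $A[T]$-module is extended, by Lindel and Popescu \cite{Li,Po}.
\end{proof}

\section{Main Theorem 2}

In this section we prove (\ref{1b}). We keep the notation (\ref{model}), with $k=\BQ$.

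The scheme $C$ is a limit of connected affine schemes $C_1$, \'etale over $\BA^1_S$, with $C_1\otimes_BA=\BA^1_A$. Fix such a $C_1$, with its map $j:C\to C_1$. Let $\ol C_1$ be the normalisation of $\BP^1_S$ in the function field of $C_1$. It is finite over $\BP^1_S$ and contains $C_1$ as an open subscheme. Give $\ol C_1\setminus C_1$ its reduced structure and put
\[
X=C_1\times_SC,\qquad\ol X=\ol C_1\times_SC,\qquad X_\infty=(\ol C_1\setminus C_1)\times_SC.
\]
Write $T_1,T_2$ for the coordinates on the two factors of $X$, and $q:X\to C$ for the second projection. For $c\in\BQ$, the smooth curve $q$ has two sections
\[
\Delta=(j,1),\qquad\Sigma=(j\sigma_c\pi,1).
\]
Their images are relative Cartier divisors on $\ol X$ which do not meet $X_\infty$. Let $\CL=\CO(\Delta-\Sigma)$, and let $e$ be its rational section with divisor $\Delta-\Sigma$. Then $e$ trivialises $\CL$ along $X_\infty$.

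The next lemma plays the part that divisibility of $SK_1$ plays in \cite{Ke}.

\begin{lemma}\label{div}
For every $m\geq1$, there are a line bundle $N$ on $\ol X$, a trivialisation $\nu$ of $N|_{X_\infty}$ and an isomorphism $N^{2m}\simeq\CL$ taking $\nu^{2m}$ to $e|_{X_\infty}$.
\end{lemma}

\begin{proof}
Line bundles trivialised along $X_\infty$ are classified by $H^1_{\et}(\ol X,\CG)$, where $\CG$ is the sheaf of units equal to $1$ on $X_\infty$. Let $\iota:X\to\ol X$ be the inclusion. Since $2m$ is invertible, the sequence
\[
1\longrightarrow\iota_!\mu_{2m}\longrightarrow\CG\xrightarrow{\ 2m\ }\CG\longrightarrow1
\]
is exact. We must show that the image of $(\CL,e)$ in $H^2_{\et}(\ol X,\iota_!\mu_{2m})$ is zero.

By (\ref{hensel})(4) for the pair $(D,ID)$, it suffices to check this on
\[
\ol X\otimes_DD/ID=(\ol C_1\otimes_BA)\times\Spec\BQ[T_2].
\]
Here the coefficient sheaf is pulled back from the first factor. By homotopy invariance of \'etale cohomology, it suffices to check on $T_2=c$. There the sections $\Delta$ and $\Sigma$ coincide, so $(\CL,e)$ is trivial.
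\end{proof}

\begin{proposition}\label{rigid}
Let $M$ be a strictly $\BA^1$-invariant sheaf over $\BQ$ with an action of $\Gm$. Suppose that $M(F)$ is torsion for every finitely generated field $F$ containing $\sqrt{-1}$. Then
\[
\pi^*:H^i(S,M^L)\longrightarrow H^i(C,M^L)
\]
is bijective for $i\geq3$.
\end{proposition}

\begin{proof}
The map is injective since $\pi$ has a section. Let $\alpha\in H^i(C,M^L)$. Choose $C_1$ and a cocycle $a=(a_x)\in C^i(C_1,M^L)$ such that $j^*a$ represents $\alpha$. Choose $c\in\BQ$ such that $T-c$ vanishes at none of the finitely many points $x$ with $a_x\neq0$. We use (\ref{rs}) and (\ref{twist}) throughout.

If $\sqrt{-1}\in\kappa(x)$, then $a_x$ is torsion. Otherwise, its restriction to $\kappa(x)(\sqrt{-1})$ is torsion. The transfer of that restriction is $ha_x$, since the trace form $\form{2,-2}$ is hyperbolic. So there is $m\geq1$ with
\[
mh\,a_x=0\qquad\text{for all }x.
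\]
Take $N$ and $\nu$ from (\ref{div}) for these $C_1$, $c$ and $m$.

\medskip
{\it Step 1. A chain on $X$.}
Let $a'=(a'_z)$ be the pullback of $a$ to $X$. The points $z$ with $a'_z\neq0$ do not lie on $\Sigma$, by the choice of $c$. They do not lie on $\Delta$, because a point of $\Delta$ of codimension $i$ in $X$ maps to a point of codimension $i-1$ in $C_1$.

For a local generator $n$ of $N$, put $F_n=e/n^{2m}$. Define
\[
b_z=[F_n(z)]\,a'_z,
\]
an element with coefficients in $M_{1-i}$. Changing $n$ multiplies $F_n$ by a $2m$-th power. By (\ref{mw}) and the choice of $m$, this does not change $b_z$. So $b=(b_z)$ is well defined, and we may compute each of its residues with whichever generator we like.

\medskip
{\it Step 2. Pushing forward.}
Trivialise $\omega_{X/C}$ by $dT_1$. Define $q_*$ to be the transfer at points which are closed in their fibre, and zero at the other points. Then $q_*b\in C^{i-1}(C,M^L)$. We claim that
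\begin{equation}\label{push}
\partial q_*b=q_*\partial b.
\end{equation}
First let $v$ be a valuation of $\kappa(z)$ with centre $w\in X_\infty$. Choose $n$ near $w$ with $n(w)=\nu(w)$. Then $F_n$ is a unit at $w$ with value $1$. Hence
\begin{equation}\label{infty}
\partial_vb_z=\epsilon[1]\partial_va'_z=0.
\end{equation}

Now we compare the contributions of $b_z$ to the two sides of (\ref{push}) at a point $y\in C^{(i)}$. Suppose that $z$ is closed in its fibre and that $q(z)$ specialises to $y$. Since transfers commute with residues, the contribution on the left is $\sum_v\tr_{\kappa(v)/\kappa(y)}\partial_vb_z$. Here $v$ runs over the points above $y$ of the normalisation of $\ol{\{q(z)\}}$ in $\kappa(z)$. Each $v$ has a centre on $\ol X$, since $\ol X$ is proper over $C$. Those with centre in $X_\infty$ contribute zero by (\ref{infty}). Grouping the others by their centres gives the contribution on the right.

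If $z$ is a generic point of its fibre, the contribution on the left is zero. That on the right can be nonzero only for $y=q(z)$. It then vanishes by (\ref{infty}) and the reciprocity law on the smooth proper curve over $\kappa(y)$ with function field $\kappa(z)$. This proves (\ref{push}).

\medskip
{\it Step 3. The boundary of $b$.}
If $w\in X$ lies outside $\Delta\cup\Sigma$, then $F_n$ is a unit at $w$. As $a'$ is a cocycle, $\partial_wb=0$.

The scheme $C_1$ is \'etale over $\BA^1_S$, and $V(T-c)=\sigma_c(S)$ in $C$ by (\ref{monic})(1). So on a neighbourhood of $\Delta\cup\Sigma$, the functions $T_1-T_2$ and $T_1-c$ are equations for $\Delta$ and $\Sigma$. Locally there,
\[
F_n=u_n\,\frac{T_1-T_2}{T_1-c}
\]
with $u_n$ a unit. The square classes of the $u_n|_\Delta$ come from a $\mu_2$-torsor on $\Delta\simeq C$, namely $N^m|_\Delta$ with the resulting trivialisation of its square. The same holds on $\Sigma$. By (\ref{hensel})(4) and homotopy invariance,
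\[
H^1_{\et}(C,\mu_2)=H^1_{\et}(A[T],\mu_2)=H^1_{\et}(A,\mu_2)=H^1_{\et}(S,\mu_2).
\]
So the classes $\form{u_n|_\Delta}$ and $\form{u_n|_\Sigma}$ are pulled back from sections $\omega_1,\omega_2$ of the sheaf $\GW$ on $S$, each locally the class of a unit.

Put $C^\circ=C\setminus V(T-c)$. Over $C^\circ$, the two sections are disjoint. Let $w\in\Delta$ be a point above $C^\circ$, of codimension $i+1$ in $X$ and in the support of $a'$. Its image $x\in C_1$ has codimension $i$. Near $w$, the support of $a'$ is the regular curve $\Spec\kappa(x)\times_SC$, with uniformiser $T_1-T_2$, and $a'$ is the pullback of $a_x$. Hence the part of $\partial([T_1-T_2]a')$ on $\Delta$ is $j^*a$.

Let $a_c\in C^i(S,M^L)$ be the part of $\partial([T-c]a)$ supported on $j\sigma_c(S)\simeq S$. Since $\partial$ commutes with smooth pullback, the part of $\partial([T_1-c]a')$ on $\Sigma$ is $\pi^*a_c$.

Expand $[F_n]$ by (\ref{mw}). Terms of the form $[\text{unit}]a'$ have no boundary. Together with (\ref{push}), this gives, on $C^\circ$,
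\begin{equation}\label{rel}
\partial q_*b=\form{T-c}\bigl(\epsilon_1\omega_1\,j^*a+\epsilon_2\omega_2\,\pi^*a_c\bigr).
\end{equation}
Here $\epsilon_1,\epsilon_2\in\{\pm\form{\pm1}\}$ are constants which depend only on the conventions for determinant lines.

\medskip
{\it Step 4. Conclusion.}
On $C^\circ$, all the multipliers in (\ref{rel}) are invertible and commute with $\partial$. So $j^*a$ differs on $C^\circ$ by a boundary from $\pi^*a''$, where
\[
a''=-\epsilon_1\epsilon_2\omega_1\omega_2\,a_c\in C^i(S,M^L).
\]
Pullback of chains from $S$ to $C^\circ$ is injective, as one sees by specialising in each fibre along the section $\sigma_{c+1}$. Hence $a''$ is a cocycle. Let $\beta$ be its class.

Then $\alpha-\pi^*\beta$ vanishes on $C^\circ$. By (\ref{monic})(1), it comes from $H^i_{V(T-c)}(\BA^1_S,M^L)$. This group maps to zero in $H^i(\BA^1_S,M^L)$, because restriction to $T=c+1$ is injective on the latter. Therefore $\alpha=\pi^*\beta$.
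\end{proof}

\begin{theorem}\label{main2}
Let $A$ be a $\BQ$-algebra and let $P$ be a projective $A[T]$-module. If $P_f$ has a unimodular element for some monic $f$, then $P$ has a unimodular element.
\end{theorem}

\begin{proof}
By (\ref{reduce}), we may work in the situation of (\ref{model}). It suffices to lift the classifying map $\xi:C\to\BGL_r$ of $\wt P$ to $\BGL_{r-1}$.

The cofibre of $\BGL_{r-1}\to\BGL_r$ is the Thom space of the universal bundle. Its Thom class gives the map $c_r:\BGL_r\to K(\BZ(r),2r)$, together with a null-homotopy on $\BGL_{r-1}$. Let $\CK$ be the fibre of $c_r$. We obtain a factorisation
\[
\BGL_{r-1}\longrightarrow\CK\longrightarrow\BGL_r.
\]
On fibres over $\BGL_r$, the first map is the map $\theta$ of (\ref{afh}). So its fibre $\CF$ is simply connected, and each $\pi_n(\CF)$ satisfies the hypothesis of (\ref{rigid}). Since $r\geq3$, the space $\CK$ is connected and $\pi_1\CK=\Gm$.

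By (\ref{move}), $\wt P_T$ has a unimodular element. Hence $c_r(\wt P)\in\CH^r(C)$ is supported on $V(T)=\sigma_0(S)$. Write it as $\sigma_{0*}x$ with $x\in\CH^{r-1}(S)$. As $V(T)$ is a principal divisor,
\[
c_r(\wt P)=\sigma_{0*}\sigma_0^*\pi^*x=[V(T)]\cdot\pi^*x=0.
\]
So $\xi$ lifts to $\CK$. The homotopy classes of lifts form a torsor under $H^{2r-1}(C,\BZ(r))$.

By (\ref{move}) again, $\xi\sigma_0$ has a lift $\zeta:S\to\BGL_{r-1}$. The map
\[
\sigma_0^*:H^{2r-1}(C,\BZ(r))\longrightarrow H^{2r-1}(S,\BZ(r))
\]
is surjective. We can therefore choose the lift $\xi':C\to\CK$ so that $\zeta$ lifts $\xi'\sigma_0$.

With coefficients $\pi_n(\CF)^L$, the map $\sigma_0^*$ is surjective in every degree. It is bijective in degrees $\geq3$ by (\ref{rigid}). Thus
\[
H^{n+1}(C,S;\pi_n(\CF)^L)=0\qquad(n\geq2).
\]
Apply (\ref{obs}) to $\BGL_{r-1}\to\CK$ and the single morphism $\sigma_0:S\to C$. It shows that $\xi'$ lifts to $\BGL_{r-1}$. By (\ref{morel}), $\wt P$ has a unimodular element, and so does $P=\wt P/I\wt P$.
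\end{proof}

\begin{remark}
Lemma \ref{div} needs the integer $2m$ to be invertible, and we have no control over its prime factors. For this reason the proof of (\ref{main2}) does not extend to positive characteristic.
\end{remark}

\begin{corollary}
Let $A$ be an algebra over a field $K$ of characteristic zero and let $P$ be a projective $A[T_1,\ldots,T_n]$-module. If $P$ acquires a unimodular element over $A\otimes_KK(T_1,\ldots,T_n)$, then $P$ has a unimodular element.
\end{corollary}

\begin{proof}
The module $P_g$ has a unimodular element for some nonzero $g\in K[T_1,\ldots,T_n]$. After a linear change of variables and scaling, $g$ is monic in $T_n$. Apply (\ref{main2}) to the ring $A[T_1,\ldots,T_{n-1}]$.
\end{proof}

\end{document}
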